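\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\renewcommand\P{\mathbb P}
\newcommand\E{\mathbb E}
\newcommand\1{\mathbf 1}
\newcommand\Be{\mathbf e}
\newcommand\Bg{\mathbf g}
\newcommand\CE{\mathcal E}
\newcommand\CD{\mathcal D}
\newcommand\CZ{\mathcal Z}
\newcommand\la{\lambda}
\newcommand\eps{\varepsilon}
\newcommand\ii{\mathrm i}
\newcommand\wb{\overline}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\Div{div}
\DeclareMathOperator\Sym{Sym}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{The Law of the Minimum Eigenvalue Gap of the Laplacian of Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

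\begin{abstract}
We show that, for fixed $p$, the minimum eigenvalue gap of the Laplacian of $G(n,p)$ has order exactly $1/n$ and an explicit Rayleigh limit law. More generally, the smallest gaps over the whole spectrum converge to a Poisson process, which is the same for all i.i.d.\ subgaussian edge weights, discrete or not. The proof uses neither Dyson Brownian motion nor exact formulas for Gaussian ensembles. A resampling argument shows that the normalized density of small gaps does not depend on the scale, and a sum rule computes this density from the global eigenvalue distribution.
\end{abstract}
\maketitle

\section{Introduction}

Let $L_n$ be the combinatorial Laplacian of the Erd\H os--R\'enyi graph $G(n,p)$, with $0<p<1$ fixed, and let $\delta_{\min}(L_n)$ be the smallest difference between two consecutive eigenvalues of $L_n$. Building on work of Nguyen, Tao and Vu \cite{NTV} for the adjacency matrix, Christoffersen, Luh, Nguyen and Wang showed that $\delta_{\min}(L_n)$ is positive with high probability, in the following quantitative form.

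\begin{theorem}[{\cite[Theorem 1.2]{CLNW}}]
For fixed $A$ and $\delta\ge n^{-A}$, each consecutive gap of $L_n$ is at most $\delta n^{-1/2}$ with probability $O(n^{o(1)}\delta)$.
\end{theorem}

This gives $\delta_{\min}(L_n)\ge n^{-3/2-o(1)}$ with high probability. The same paper asks for the law of the minimum gap of random Laplacians, and whether it is universal. We answer both questions.

In random matrix theory, the law of the smallest gaps was found by Vinson and by Ben Arous and Bourgade \cite{BB} for unitary ensembles, and by Feng, Tian and Wei \cite{FTW} for the GOE. Bourgade \cite{B} proved universality in the bulk for Wigner matrices whose entries satisfy a smoothness condition, and Zhang \cite{Zh} treated a class of complex Wigner matrices whose entries may be discrete. For general subgaussian Wigner matrices, a tail bound linear in the size of the gap is proved in \cite{CJMS}. These results concern matrices with independent entries or invariant laws.

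For the Laplacian, the limiting spectral density is the free convolution $\rho$ of the semicircle law and the standard Gaussian \cite{BDJ}. Its Stieltjes transform is the unique solution with $\Im m>0$ of
\begin{equation}\label{eq:m}
m(z)=\int\frac{e^{-x^2/2}}{x-z-m(z)}\,\frac{dx}{\sqrt{2\pi}},\qquad \Im z>0 .
\end{equation}
Huang and Landon \cite{HL} proved GOE statistics in the bulk on the scale of the mean spacing, and Campbell, Luh and O'Rourke \cite{CLO} recently proved Poisson statistics for the extreme eigenvalues. The minimum gap lies a factor $\sqrt n$ below the mean spacing. It also involves the whole spectrum, including the Gaussian tails of $\rho$, where eigenvectors need not be delocalized. It is this quantity that enters the mixing bounds for quantum walks \cite{CLR} and the other applications surveyed in \cite{CLNW}.

Our main result is the following.

\begin{theorem}[Minimum gap of the Laplacian]\label{thm:main}
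Let $0<p<1$ be fixed. For every $t\ge0$,
\[
\lim_{n\to\infty}\P\big(n\,\delta_{\min}(L_n)>t\big)=\exp\Big(-\frac{\kappa\,t^2}{p(1-p)}\Big),
\qquad\text{where }\ \kappa=\frac{\pi^2}{12}\int_\R\rho(E)^3\,dE .
\]
\end{theorem}

{\bf Notations.} The letters $C,c$ denote positive constants that may change from line to line. An event holds \emph{with overwhelming probability} (w.o.p.) if its probability is $1-n^{-\omega(1)}$, uniformly in all parameters. By a diagonal argument, ``$A\le n^{o(1)}B$ w.o.p.'' is equivalent to ``$A\le n^\eps B$ w.o.p.\ for each fixed $\eps>0$''. All variables whose expectations we take are $n^{O(1)}$, so we discard events of probability $n^{-\omega(1)}$ without comment. A \emph{cutoff} is a sequence $\Lambda=\Lambda_n\ge1$ with $\Lambda^2=o(\log n)$. We write $\|\cdot\|$ for Euclidean and operator norms, $\|\cdot\|_{HS}$ for the Hilbert--Schmidt norm, and $\|x\|_{\R/\Z}=\dist(x,\Z)$.

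\section{Additional Main Results and Our Approach}

\subsection{The Poisson Limit for the Centered Model}
Let $\xi$ be a real subgaussian variable of mean zero and variance one. To each edge $e=ab$ of the complete graph attach an independent copy $\xi_e$, and put $X_e=X_{ab}=X_{ba}=\xi_e/\sqrt n$, $X_{aa}=0$ and $D_a=\sum_bX_{ab}$. Define
\[
H=\operatorname{diag}(D_a)-X=\sum_eX_e\ell_e,\qquad \ell_e=(\Be_a-\Be_b)(\Be_a-\Be_b)^T .
\]
Since $H\1=0$, we regard $H$ as an operator on $V=\1^\perp$. Its eigenvalues there are $\la_1\le\dots\le\la_{n-1}$, with orthonormal eigenvectors $u_i$. The rescaled gaps are
\[
x_i=n(\la_{i+1}-\la_i).
\]

\begin{theorem}[Universality of the smallest gaps]\label{thm:poisson}
Let $B_1,\dots,B_l$ be disjoint sets of the form $I\times J$, where $I\subset\R$ is an interval, possibly unbounded, and $J\subset[0,\infty)$ is a bounded interval. The numbers of points
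$\big(\la_i,\ n^{3/2}(\la_{i+1}-\la_i)\big)$
in $B_1,\dots,B_l$ converge jointly in law to independent Poisson variables with means
\[
\int_{B_j}\frac{\pi^2}{6}\rho(E)^3\,y\,dE\,dy .
\]
In particular, $\P\big(n^{3/2}\min_i(\la_{i+1}-\la_i)>t\big)\to e^{-\kappa t^2}$.
\end{theorem}

Changing a single edge moves a bulk eigenvalue by about $n^{-3/2}$, which is the size of the gaps in question. This is the obstacle to the usual entry-by-entry comparison with a Gaussian model. We instead compare $H$ with itself at different scales, in two steps.
\begin{enumerate}
\item Step 1. The gap between two close eigenvalues is the length of a vector in $\R^2$, the traceless part of a $2\times2$ block. Resampling a few edges preserves the law of $H$ and makes this vector perform a random walk. Hence its density is flat near the origin, from the scale $x_i\approx n^{-1/2}$ up to $x_i\approx n^{-\delta}$.
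\item Step 2. At the scale $n^{-\delta}$ we compute this density by an integration by parts.
\end{enumerate}

\subsection{Delocalization in the Whole Spectrum}
Both steps need information outside the fixed energy windows covered by \cite{HL}. In the tails, we show that eigenvectors are still flat on the vertices of typical degree.

\begin{theorem}\label{thm:deloc}
Fix a constant $K$ and a cutoff $\Lambda$. There is $c_0\in(0,1/2)$ such that, w.o.p.:
\begin{enumerate}
\item[(i)] every interval of length $1/n$ contains at most $n^{o(1)}$ eigenvalues;
\item[(ii)] $\displaystyle\sum_i\frac{u_i(a)^2}{|\la_i-E|+1/n}\le n^{o(1)}$ for all $a$ and $E$ such that $|E|\le\Lambda$ or $|D_a|\le K$;
\item[(iii)] $\big|n^{-1}\sum_if(\la_i)-\int f\rho\big|\le n^{-c_0}$ for all $1$-Lipschitz $f$ with $|f|\le1$.
\end{enumerate}
\end{theorem}

The proof combines the multiscale bootstrap described in \cite{BK} with the high-moment integration by parts of \cite{HKR,LS}.

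\subsection{Joint Repulsion}
The next estimate rules out clusters of three eigenvalues, and also small gaps in the far tails.

\begin{theorem}\label{thm:repulsion}
Fix $k$ and a cutoff $\Lambda$. Uniformly in distinct indices $i_1,\dots,i_k$ and in $t_1,\dots,t_k\ge n^{-1/2}$,
\[
\P\big(x_{i_j}\le t_j\text{ and }|\la_{i_j}|\le\Lambda\text{ for all }j\big)\le n^{o(1)}\prod_jt_j^2 .
\]
For $k=1$ the condition $|\la_{i_1}|\le\Lambda$ can be omitted.
\end{theorem}

\subsection{Independence of the Scale}
A \emph{weight} is an $O(1)$-Lipschitz function $\theta:\R\to[0,1]$ supported in $[-\Lambda,\Lambda]$ for some cutoff $\Lambda$. A \emph{$\gamma$-profile} is a function $\phi\ge0$ supported in $[0,n^\gamma]$ such that $\Bg\mapsto\phi(\|\Bg\|)$ is smooth on $\R^2$, has integral one, and is $O(1)$ together with each of its derivatives. Both may depend on $n$. For weights $\theta_1,\dots,\theta_k$ and profiles $\phi=(\phi_1,\dots,\phi_k)$, put
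\[
A(t,\phi)=(nt^2)^{-k}\;\E\sum_{i_1,\dots,i_k\text{ distinct}}\ \prod_{j=1}^k\theta_j(\la_{i_j})\,\phi_j(x_{i_j}/t).
\]

\begin{theorem}\label{thm:flat}
Fix $k$ and $0<\delta<1/2$, and let $\gamma>0$ be sufficiently small. For any $\gamma$-profiles $\phi,\phi'$ and any $t,t'\in[n^{-1/2},n^{-\delta}]$, we have $A(t,\phi)-A(t',\phi')\to0$.
\end{theorem}

At $t=n^{-1/2}$ the random walk is observed on the scale of one step, so we must show that its steps do not lie near a lattice. This is a weak form of the no-structure delocalization of \cite{CLNW}, needed here for combinations of several eigenvectors. We prove it directly, by a net argument in the style of \cite{RV}. Our resampling plays the role of the neighbor reshuffling in \cite{CLNW}.

\subsection{The Sum Rule}
\begin{theorem}\label{thm:sum}
Fix $k$, and let $\delta>0$ and then $\gamma>0$ be sufficiently small. There are $\gamma$-profiles $\phi$ for which
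\[
A(n^{-\delta},\phi)=\prod_{j=1}^k\Big(\frac\pi{12}\int\theta_j\rho^3\Big)+o(1).
\]
\end{theorem}

The motivation is as follows. On real symmetric matrices, $\sum_{i<j}\log|\la_i-\la_j|$ is harmonic away from the matrices with a repeated eigenvalue, which form a set of codimension two. Its Laplacian therefore counts nearly repeated eigenvalues. After an integration by parts, the same Laplacian becomes a macroscopic quantity. The regularized identity that we use is a second-order loop equation, evaluated below the mean spacing. Microscopic loop equations are used in \cite{BH} to characterize local statistics, and the geometry of the matrices with a repeated eigenvalue is related to small GOE gaps in \cite{BKL}.

\subsection{Further Remarks}
For the semicircle density, the formula for $\kappa$ gives $1/16$, in agreement with \cite{FTW}. Theorem \ref{thm:poisson} also gives the limit law of the $k$-th smallest gap, and shows that its location has limiting density proportional to $\rho^3$. We do not treat sparse graphs, where one edge moves an eigenvalue by much more than the minimum gap.

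\section{Supporting Lemmas}

We may assume that $|\xi|\le\log n$. Indeed, conditioning on $\max_e|\xi_e|\le\frac12\log n$ and then recentering and normalizing changes $H$ on $V$ by an affine map that is $n^{-\omega(1)}$-close to the identity. The law of $\xi$ now depends on $n$, but it is uniformly subgaussian, and this is all we use.

By the standard norm bound and Hoeffding's inequality, w.o.p.\ $\|X\|\le C$, $\max_a|D_a|\le\log n$ and $\|H\|\le2\log n$. Also, w.o.p.,
\begin{equation}\label{eq:deg}
\sup_x\big|n^{-1}\#\{a:D_a\le x\}-\P(N(0,1)\le x)\big|\le n^{-1/5}.
\end{equation}
To see this, smooth the indicator on the scale $n^{-1/4}$, and use the Berry--Esseen theorem for the mean and the bounded differences inequality for the fluctuation.

The function $m$ satisfies $|m|\le1$ and $|m'|\le C$ on the upper half-plane \cite[Section 3.1]{HL}. On the real line we write $m(E)=\alpha(E)+\ii\pi\rho(E)$, so that $\alpha$ and $\rho$ are bounded and Lipschitz.

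Write $\partial_e=\partial/\partial X_e$, and let $\sup_e$ denote the supremum over $|X_e|\le n^{-1/2}\log n$ with the other variables fixed. Let $\Sym(V)$ be the space of symmetric operators on $V$, viewed as $n\times n$ matrices that annihilate $\1$.

\begin{lemma}[Integration by parts]\label{lem:ibp}
For a smooth function $f$ of the variables $X_e$,
\begin{equation}\label{eq:ibp}
\E X_ef=n^{-1}\E\,\partial_ef+O\big(n^{-3/2}\,\E\sup\nolimits_e|\partial_e^2f|\big).
\end{equation}
For a smooth vector field $M:\Sym(V)\to\Sym(V)$, evaluated at $H$,
\begin{equation}\label{eq:div}
\E\Big[\Div M+\frac n2\tr(XM)\Big]=O\Big(n^{-1/2}\sum_{e=ab}\E\sup\nolimits_e|\partial_e^2M_{ab}|\Big).
\end{equation}
\end{lemma}
\begin{proof}
For \eqref{eq:ibp}, expand $f$ and $\partial_ef$ around $X_e=0$. The $\ell_e$ form a basis of $\Sym(V)$, and $M=-\sum_eM_{ab}\ell_e$. Thus $\Div M=-\sum_e\partial_eM_{ab}$, while $\tr(XM)=2\sum_eX_eM_{ab}$.
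\end{proof}

\begin{lemma}[Small balls around algebraic sets]\label{lem:tube}
Let $S$ be a sum of independent random vectors in $\R^N$, $N\le n^{o(1)}$, each within $n^{o(1)}\eps$ of its mean. Suppose that $S$ has covariance at least $s^2I$. Let $\CZ$ be a real algebraic set defined by polynomials of degree at most $n^{o(1)}$, of codimension at least a fixed integer $c\le N$. Then
\[
\P\big(\dist(S,\CZ)\le n^{o(1)}\eps\big)\le n^{o(1)}(\eps/s)^c+n^{-\omega(1)} .
\]
\end{lemma}
\begin{proof}
We use two published results. Zaitsev \cite{Za} proved that if the summands are within $\tau$ of their means and $S'$ is Gaussian with the mean and covariance of $S$, then for all Borel sets $B$ and all $y>0$,
\[
\P(S\in B)\le\P(\dist(S',B)\le y)+CN^{5/2}\exp\big(-y/(CN^{5/2}\tau)\big).
\]
So we may replace $S$ by $S'$. Conditioning on an independent summand, we may assume that the covariance is $s^2I$.

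Basu and Lerario \cite[Theorem 1.1]{BL} proved that if $U$ is uniform in a ball of radius $r$ and the degrees are at most $d$, then
\[
\P(\dist(U,\CZ)\le y)\le4(4Ndy/r)^c\big(1+(4d+1)y/r\big)^{N-c}.
\]
Hence this probability is always at most $4e(5Ndy/r)^c$. Finally, $S'$ is uniform in a ball of random radius $s\chi_{N+2}$, where $\chi_{N+2}$ is a chi variable, and $\E\chi_{N+2}^{-c}=O(1)$.
\end{proof}

\begin{lemma}[Perturbation]\label{lem:pert}
Let $A,\Delta$ be symmetric, $\CE\subset\R$ finite and nonempty, $r>0$, and $\psi(x)=\dist(x,\CE)+r$. Suppose that $\|\psi(A)^{-1/2}\Delta\psi(A)^{-1/2}\|\le\beta\le1/20$. Let $W$ be the span of the eigenvectors of $A$ with eigenvalues within $10r$ of $\CE$, and let a subscript $W$ denote compression to $W$.
\begin{enumerate}
\item[(i)] $|\la_i(A+\Delta)-\la_i(A)|\le\beta\psi(\la_i(A))$ for all $i$.
\item[(ii)] If $\la_i(A)$ is within $r$ of $\CE$ and is the $j$-th eigenvalue of $A_W$, then
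$|\la_i(A+\Delta)-\la_j((A+\Delta)_W)|\le44\beta^2r$.
\end{enumerate}
\end{lemma}
\begin{proof}
The matrix $A+\Delta$ lies between $A\pm\beta\psi(A)$, and the functions $x\pm\beta\psi(x)$ are increasing. This gives (i). For $v\in W$ and $v'\perp W$,
\[
2|\langle v,\Delta v'\rangle|\le44\beta^2r\|v\|^2+\tfrac14\langle v',\psi(A)v'\rangle .
\]
Hence $A+\Delta$ lies between the two matrices $\big((A+\Delta)_W\pm44\beta^2r\big)\oplus\big(A\pm\frac12\psi(A)\big)_{W^\perp}$. Each eigenvalue of the second block stays on its original side of $\la_i(A)$, at distance more than $3r$. The $j$-th eigenvalue of the first block is within $11\beta r+44\beta^2r<r$ of $\la_i(A)$. It is therefore the $i$-th eigenvalue of the direct sum, and (ii) follows.
\end{proof}

For a subspace $W\subset V$, let $w_a$ be the projection of $\Be_a$ onto $W$. For $T\subset[n]$ put
\[
\nu_T(W)=\min\Big\{\sum_{a\in T}(u(a)-\mu)^2:\ u\in W,\ \|u\|=1,\ \mu\in\R\Big\}.
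\]
This is increasing in $T$, and $\nu_{[n]}(W)=1$.

\begin{lemma}\label{lem:cov}
\textup{(i)} For every symmetric operator $\Theta$ on $W$,
\[
\sum_{ab\subset T}\langle w_a-w_b,\Theta(w_a-w_b)\rangle^2\ge2\nu_T(W)^2\|\Theta\|_{HS}^2 .
\]
\textup{(ii)} Suppose that $|T|\ge n/2$, $\nu_T(W)\ge n^{-o(1)}$, and $\|w_a\|^2\le n^{-1+o(1)}$ for $a\in T$. If $S$ contains each vertex independently with probability $(\log n)^{-4}$, then $\nu_{S\cap T}(W)\ge n^{-o(1)}$ w.o.p.
\end{lemma}
\begin{proof}
(i) Center the $w_a$ over $T$. Then $Q=\sum_{a\in T}w_aw_a^T$ has least eigenvalue $\nu_T(W)$. In $\ell^2(T^2)$, the term $-2\langle w_a,\Theta w_b\rangle$ is orthogonal to the other terms of the quadratic form, and its squared norm is $4\tr(\Theta Q\Theta Q)$.

(ii) For $u\in W$, the sum $\sum_T(u(a)-\mu)^2$ is at least $n^{-o(1)}\|u\|^2$ and at least $(|\mu|\sqrt{n/2}-\|u\|)_+^2$. So the vectors $v_a=(w_a,n^{-1/2})$ satisfy $\sum_Tv_av_a^T\ge n^{-o(1)}I$. Now apply the matrix Chernoff inequality \cite{Tr}.
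\end{proof}

\section{Delocalization: Proof of Theorem \ref{thm:deloc}}

In this section $H$ is an $n\times n$ matrix; the extra zero eigenvalue does not affect the theorem. Put $z=E+\ii\eta$, $G=(H-z)^{-1}$, $m_n=n^{-1}\tr G$ and $\Gamma=\eta+\Im m_n$. The Stieltjes transform $F$ of a positive measure satisfies $|F'|\le\Im F/\eta$. Consequently $\eta\Im F$ and $\eta|F|$ increase with $\eta$, and $\Im F/\eta$ decreases. Given $\eps$, define the random domain
\[
\CD_c=\{z:\ |E|\le n,\ 1/n\le\eta\le1,\ n\eta\Gamma\ge cn^\eps\}.
\]

\begin{prop}\label{prop:local}
For each $\eps\in(0,1/2]$ there is $\tau>0$ such that, w.o.p., for all $a$ and all $z\in\CD_1$,
\[
|G_{aa}^{-1}-(D_a-z-m_n)|\le n^{-\tau}\Gamma .
\]
\end{prop}
\begin{proof}
Let $a\notin J\subset[n]$, and let $K$ be the resolvent of $H$ with the rows and columns in $J\cup\{a\}$ deleted. Put
\[
x=(X_{ab})_{b\notin J\cup\{a\}},\qquad y=Kx,\qquad F=x^TKx,\qquad m_K=n^{-1}\tr K .
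\]
By Schur's formula, the resolvent with only $J$ deleted has $aa$ entry $(D_a-z-F)^{-1}$. We prove by induction on $l\ge1$ that, for every fixed $c>0$ and every fixed bound on $|J|$, w.o.p.
\begin{equation}\label{eq:ind}
|F-m_n|\le n^{-\tau}\Gamma\qquad\text{on }\CD_c\cap\{\eta\ge n^{-l\tau}\}.
\end{equation}
The case $l=\lceil1/\tau\rceil$, $J=\emptyset$ is the proposition.

Write $A\lesssim B$ for $A=O(n^{C\tau}B)$ with $C$ absolute, and let $\Psi=n^{-\eps/2}$. Interlacing gives $m_K-m_n=O(1/n\eta)$. Since $\Gamma\ge\eta$, on $\CD_{c/8}$ we have $(n\eta\Gamma)^{-1}\lesssim\Psi^2$ and $(\sqrt n\,\Gamma)^{-1}\lesssim\Psi$.

\emph{A priori bounds.} We claim that w.o.p., on $\CD_{c/8}\cap\{\eta\ge n^{-l\tau}\}$,
\begin{equation}\label{eq:apriori}
|K_{bb}|\lesssim\Gamma^{-1},\quad\sum_b|K_{bb}|^2\lesssim n,\quad\Im F\lesssim\Gamma,\quad|F-m_K|\lesssim\Gamma,\quad|y_b|\lesssim1 .
\end{equation}
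For $l=1$ this follows from $\|K\|\le n^\tau$ and $\|x\|\le\log n$. For $l>1$, let $\eta'=\min(1,n^\tau\eta)$. The point $E+\ii\eta'$ is still in $\CD_{c/8}$, and the values of $\Gamma$ at the two heights agree up to a factor $n^\tau$. At height $\eta'$, the induction hypothesis for $J\cup\{a\}$ gives $\Im K_{bb}\ge\frac12\Gamma|K_{bb}|^2$, which implies the first two bounds. The hypothesis for $J$ gives the next two. Monotonicity transfers the first three bounds to height $\eta$, and the fourth follows by integrating $|F'|+|m_K'|$. Finally,
\[
|\partial_\eta y_b|=|(Ky)_b|\le(\Im K_{bb}\,\Im F)^{1/2}/\eta\lesssim1/\eta
\]
at all heights between $\eta$ and $1$, and integration gives the last bound.

\emph{Derivatives.} The variable $x_b$ enters $K$ through the diagonal entry $D_b$. With $\partial_b=\partial/\partial x_b$,
\[
\partial_bK_{bb}=-K_{bb}^2,\quad\partial_by_b=K_{bb}(1-y_b),\quad\partial_bF=2y_b-y_b^2,\quad\partial_bm_K=-(K^2)_{bb}/n .
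\]
Changing $x_b$ by $h=O(n^{-1/2}\log n)$ multiplies $K_{bb}$ and $1-y_b$ by $(1+hK_{bb})^{-1}=1+o(1)$, and multiplies $(K^2)_{bb}$ by the square of this factor. Define
\[
v_b=\frac1{\sqrt n\,\Gamma}\Big(|y_b|+\frac{|K_{bb}|}{\sqrt n}+\frac{|K_{bb}|}{n\eta}\Big).
\]
Since $\|y\|^2=\Im F/\eta$, \eqref{eq:apriori} gives $\sum_bv_b^2\lesssim\Psi^2$. Using $|(K^2)_{bb}|\le|K_{bb}|/\eta$, we get, throughout the range of $x_b$,
\[
|y_b|\lesssim\sqrt n\,\Gamma v_b,\qquad n^{-j/2}\big(|\partial_b^jF|+|\partial_b^jm_K|\big)\lesssim\Gamma v_b\quad(j=1,2).
\]

\emph{Moments.} Fix $z$ with $\eta\ge n^{-l\tau}$. Let $\chi$ be a smooth function equal to $0$ on $[0,c/4]$ and to $1$ on $[c/2,\infty)$. Put
\[
\Gamma_K=\eta+\Im m_K,\qquad\vartheta=\chi(n^{1-\eps}\eta\Gamma_K)/\Gamma_K,\qquad Y=\vartheta(F-m_K),\qquad\Phi=\vartheta Y^{r-1}\wb Y^r,
\]
where $r\ge2$ is a fixed integer. A change of $x_b$ has rank one, so it changes $n\eta\Gamma_K$ by $O(1)$. Thus $\vartheta$ vanishes for all values of $x_b$ unless $z\in\CD_{c/8}$, and we may use \eqref{eq:apriori}. We find $|Y|\lesssim1$ and $n^{-j/2}|\partial_b^jY|\lesssim v_b$ for $j=1,2$. With $\Omega=|Y|+n^{C\tau}\Psi$, it follows that throughout the range of $x_b$
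\[
|\Phi|\lesssim\Omega^{2r-1}/\Gamma,\qquad n^{-j/2}|\partial_b^j\Phi|\lesssim v_b\Omega^{2r-2}/\Gamma\quad(j=1,2).
\]
Apply \eqref{eq:ibp} to each summand in $\E|Y|^{2r}=\E(\sum_bx_by_b-m_K)\Phi$. The term $n^{-1}\sum_bK_{bb}\Phi$ cancels $m_K\Phi$. What remains is bounded by the expectation of
\[
\frac1n\sum_b\big(|K_{bb}y_b\Phi|+|y_b\partial_b\Phi|\big)+\frac C{n^{3/2}}\sum_b\sup_{x_b}|\partial_b^2(y_b\Phi)|
\lesssim\sum_b\Big(\frac{|K_{bb}|}{\sqrt n}v_b\Omega^{2r-1}+v_b^2\Omega^{2r-2}\Big)\lesssim\Psi\Omega^{2r-1}.
\]
By H\"older's inequality, $(\E|Y|^{2r})^{1/2r}\lesssim\Psi$. If $\tau/\eps$ is a small enough absolute constant, Markov's inequality gives $|Y|\le n^{-2\tau}$ w.o.p. A union bound over a polynomially fine grid of $z$ proves \eqref{eq:ind}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deloc}]
Put $\omega=z+m_n$. On $\CD_1$, the proposition gives
\[
|G_{aa}|=(1+o(1))|D_a-\omega|^{-1},\qquad\Im G_{aa}=(1+o(1))\Gamma|G_{aa}|^2 .
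\]
Averaging over $a$ yields
\begin{equation}\label{eq:avg}
n^{-1}\sum_a|D_a-\omega|^{-2}\le2,\qquad|m_n|\le2,\qquad\Gamma\le3 .
\end{equation}
In particular, $\CD_1$ contains no point with $\eta=1/n$. So for each $|E|\le n$, its vertical section is an interval $[\eta_*,1]$ with $\eta_*>1/n$ and $n\eta_*\Gamma(E+\ii\eta_*)=n^\eps$. At most $2n^\eps$ eigenvalues lie within $\eta_*$ of $E$. As $\eps$ is arbitrary, (i) follows.

Suppose that $z\in\CD_1$ and $|E|\le\Lambda$, and let $h=\max(\Gamma,n^{-1/10})$. By \eqref{eq:deg}, at least $hn^{1-o(1)}$ of the $D_a$ lie within $h$ of $\Re\omega$. Then \eqref{eq:avg} forces $h\ge n^{-o(1)}$, so $\Gamma\ge n^{-o(1)}$. If instead $|D_a|\le K$ and $|E|\ge K+3$, then $|D_a-\omega|\ge1$. We may assume $\Lambda\ge K+3$. Thus in both cases of (ii), $\Im G_{aa}\le n^{o(1)}\Gamma$ for $\eta_*\le\eta\le1$. For $\eta\le\eta_*$, monotonicity gives $\eta\Im G_{aa}\le n^{\eps-1+o(1)}$. Hence $\Im G_{aa}\le n^{\eps+o(1)}$ for all $\eta\ge1/n$, and a dyadic sum over $\eta$ gives (ii).

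For (iii), take $\eps=1/2$ and $\eta=n^{-c}$ with $c$ small, so that $z\in\CD_1$. By the proposition, \eqref{eq:avg} and \eqref{eq:deg}, $m_n$ equals the Gaussian Stieltjes transform at $\omega$ up to an error $\zeta=O(n^{-2c})$. Then $m_n-\zeta$ solves \eqref{eq:m} at the point $z+\zeta$. By uniqueness, $m_n=m(z+\zeta)+\zeta=m(z)+O(n^{-2c})$. Convolving $f$ with the Poisson kernel at height $\eta$ changes it by $O(\eta\log n)$. Since the spectrum lies in $[-2\log n,2\log n]$, (iii) follows.
\end{proof}

\section{Joint Repulsion: Proof of Theorem \ref{thm:repulsion}}

We first show that even a localized eigenvector has substantial mass on the typical vertices.

\begin{lemma}\label{lem:mass}
Let $K_0$ be a large constant and $T_0=\{a:|D_a|\le K_0\}$. W.o.p., $|T_0|\ge n/2$, and $\nu_{T_0}(W)\ge(\log n)^{-4}$ for every subspace $W\subset V$ spanned by eigenvectors with eigenvalues within $10/n$ of a single point $E$.
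\end{lemma}
\begin{proof}
Fix a set $S$ with $|S|\le n/2$, a unit vector $y$ supported in $S$, and $\mu\in\R$. The variables $(Xy)_a$, $a\notin S$, are independent. By the Paley--Zygmund inequality, each is at distance at least $c/\sqrt n$ from $\mu$ with probability at least $c$. So $\|(Xy-\mu\1)_{S^c}\|\ge c$ with probability $1-e^{-cn}$, after decreasing $c$. Using $\|X\|\le C$ and a net, we obtain $c_1,c_2>0$ such that, w.o.p.,
\begin{equation}\label{eq:rip}
\|(Xy-\mu\1)_{S^c}\|\ge c_2\|y\|\quad\text{for all }|S|\le c_1n,\ y\in\R^S,\ \mu\in\R .
\end{equation}
By \eqref{eq:deg}, $S=T_0^c$ has size at most $c_1n$ if $K_0$ is large.

Suppose that a unit vector $u\in W$ satisfies $u-\mu\1=y+y'$, with $y$ supported in $S$ and $\|y'\|\le(\log n)^{-2}$. Since $u\perp\1$, we have $\|y\|\ge1/2$. Restricting the identity $(H-E)(y+y')=(H-E)u+E\mu\1$ to $T_0$ gives $\|(Xy+E\mu\1)_{T_0}\|=o(1)$. This contradicts \eqref{eq:rip}.
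\end{proof}

\subsection{Resampling}
Let $n^{-1/2}\le\sigma\le1$ and $q=\sigma^2/n$. Given a vertex set $T$, select each edge inside $T$ independently with probability $q$, and replace its weight by an independent copy. Call the result $H'=H+\Delta$, with eigenvalues $\la_i'$ and rescaled gaps $x_i'$. We use two choices of $T$.
\begin{enumerate}
\item[(a)] $T=[n]$.
\item[(b)] $T=\{a\in S:|\sum_{b\notin S}X_{ab}|\le K_0+1\}$, where $S$ is independent of $H$ and contains each vertex independently with probability $(\log n)^{-4}$.
\end{enumerate}
In case (b), given $S$, the set $T$ does not depend on the weights inside $S$. So in both cases \emph{$H'$ has the same law as $H$}. Also, w.o.p.\ $|\sum_{b\in S}X_{ab}|\le1$ for all $a$, and then
\begin{equation}\label{eq:sandwich}
S\cap T_0\subset T\subset\{a:|D_a|\le K_0+2\}.
\end{equation}
Each vertex meets at most $\log^2n$ selected edges w.o.p., so $\|\Delta\|\le1$ w.o.p.

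\begin{lemma}\label{lem:resample}
Let $\CE=\{\la_{i_1},\dots,\la_{i_k}\}$ and $\psi(x)=\dist(x,\CE)+1/n$. W.o.p., provided in case \textup{(a)} that $\CE\subset[-\Lambda,\Lambda]$,
\[
\|\psi(H)^{-1/2}\Delta\psi(H)^{-1/2}\|\le\beta,\qquad\text{where }\beta=n^{o(1)}\sigma .
\]
\end{lemma}
\begin{proof}
Condition on $H$ and $T$. By Theorem \ref{thm:deloc}(ii), $\|\psi(H)^{-1/2}\ell_e\psi(H)^{-1/2}\|\le n^{o(1)}$ for $e\subset T$. So our matrix is a sum of at most $n^2$ independent terms of norm at most $n^{-1/2+o(1)}$, each nonzero with probability at most $q$. By the matrix Bernstein inequality \cite{Tr}, it is w.o.p.\ within $n^{o(1)}\sigma$ of its mean. The mean of $\Delta$ is $-q\sum_{e\subset T}X_e\ell_e$, and the last sum has norm at most $2\log n$ w.o.p. As $\psi\ge1/n$, the mean contributes at most $2\sigma^2\log n$.
\end{proof}

When $\beta\le1/20$, Lemma \ref{lem:pert}(i) gives $|x_{i_j}'-x_{i_j}|\le\beta(x_{i_j}+2)$, and hence
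\begin{equation}\label{eq:back}
x_{i_j}\le2x_{i_j}'+4\beta .
\end{equation}

\subsection{Induction on scales}
\begin{proof}[Proof of Theorem \ref{thm:repulsion}]
Indices with $t_j>1$ can be discarded. Fix $\delta>0$ with $1/2\delta$ an integer. We claim that for all integers $0\le l_j\le1/2\delta$, every cutoff $\Lambda$ and every sequence $R=n^{o(1)}$,
\begin{equation}\label{eq:scales}
\P\big(x_{i_j}\le Rn^{-l_j\delta},\ |\la_{i_j}|\le\Lambda\text{ for all }j\big)\le n^{4k\delta+o(1)}\prod_jn^{-2l_j\delta}.
\end{equation}
Rounding the $t_j$ up and letting $\delta\to0$ then gives the theorem. We use resampling (a). For the unrestricted statement with $k=1$, we use (b) and omit all conditions on $|\la_{i_1}|$.

We induct on $l=\max l_j$. The claim is trivial for $l\le2$. For $l\ge3$, put
\[
J=\{j:l_j=l\},\qquad t=n^{-l\delta},\qquad\sigma=n^\delta t ,
\]
so that $\sigma^2\le t$. We bound the probability of the event in \eqref{eq:scales} for $H'$. By \eqref{eq:back}, it implies w.o.p.\ the same event for $H$ with $l_j$ replaced by $\min(l_j,l-1)$, with $\Lambda+1$ in place of $\Lambda$, and with a larger $R=n^{o(1)}$. By induction, it suffices to show that, given such an $H$ and given $T$, the event for $H'$ has probability at most $n^{o(1)}(t/\sigma)^{2|J|}$.

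Let $W$ be as in Lemma \ref{lem:pert}, with $r=1/n$ and $\CE$ as in Lemma \ref{lem:resample}. By Theorem \ref{thm:deloc}, $d=\dim W\le n^{o(1)}$ and $\|w_a\|^2\le n^{-1+o(1)}$ for $a\in T$. Moreover $\nu_T(W)\ge n^{-o(1)}$. This is trivial in case (a), and in case (b) it follows from Lemma \ref{lem:mass}, Lemma \ref{lem:cov}(ii) and \eqref{eq:sandwich}.

Let $Y=nH'_W$. As $\beta^2\le n^{o(1)}t$, Lemma \ref{lem:pert}(ii) shows that on our event, $|J|$ of the consecutive gaps of $Y$ are at most $n^{o(1)}t$. Thus $Y$ is within Hilbert--Schmidt distance $n^{o(1)}t$ of
\[
\CZ=\{A\in\Sym(W):A\text{ has at most }d-|J|\text{ distinct eigenvalues}\}.
\]
The number of distinct eigenvalues of $A$ is the rank of $(\tr A^{i+j})_{0\le i,j<d}$. So $\CZ$ is defined by polynomials of degree at most $2d^2$. The matrices with multiplicities $d_1,d_2,\dots$ have codimension $\sum_i(d_i-1)(d_i+2)/2\ge2\sum_i(d_i-1)$. Hence $\CZ$ has codimension at least $2|J|$.

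Up to a constant matrix, $Y$ is the sum over the selected edges $e=ab$ of
\[
\sqrt n\,(\xi_e'-\xi_e)(w_a-w_b)(w_a-w_b)^T .
\]
Viewed as a sum over all $e\subset T$, it has independent terms of size at most $n^{-1/2+o(1)}\le n^{o(1)}t$. By Lemma \ref{lem:cov}(i), its covariance is at least $2qn\,\nu_T(W)^2\ge n^{-o(1)}\sigma^2$. Lemma \ref{lem:tube} gives the required bound.
\end{proof}

\section{Independence of the Scale: Proof of Theorem \ref{thm:flat}}

\subsection{Eigenvectors avoid lattices}
\begin{lemma}\label{lem:lattice}
Fix $d$, a cutoff $\Lambda$, and $0<\gamma<1/10$. W.o.p., if $y$ is a linear combination of $d$ of the $u_i$ with $|\la_i|\le\Lambda$, and $n^{-2\gamma}\le\|y\|/\sqrt n\le n^{2\gamma}$, then
\[
\sum_a\|y(a)-\mu\|_{\R/\Z}^2\ge n^{1-12\gamma}\qquad\text{for all }\mu\in\R .
\]
\end{lemma}
\begin{proof}
Put $\eps=n^{-4\gamma}$. Suppose that $y$ violates the conclusion. Complete $y/\|y\|$ to an orthonormal basis of the span of the $d$ eigenvectors, written as an $n\times d$ matrix $U$. Then $HU=UB$ with $\|B\|\le2\log n$. By Theorem \ref{thm:deloc}(ii), the rows $w_a$ of $U$ have norm at most $n^{-1/2+o(1)}$. The first column is within $\eps$ of $(v+\mu\1)/\|y\|$ for some $\mu\in[0,1]$ and some $v\in\Z^n$ with $\|v\|\le Cn^{1/2+2\gamma}$. There are at most $(Cn^{2\gamma})^n$ such $v$.

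The deterministic set of pairs $(U,B)$, where $U$ is an orthonormal frame in $V$ with these row and column properties and $\|B\|\le2\log n$, therefore contains a $C\eps$-net of size at most
\begin{equation}\label{eq:net}
C^nn^{2\gamma n}\eps^{-(d-1)n}.
\end{equation}
Some pair in this net satisfies $\|HU-UB\|_{HS}\le C\eps\log n$. For that pair, all but $O(n/\log^2n)$ rows of $\sqrt n(HU-UB)$ have norm at most $\eps\log^2n$.

Fix a pair in the net, and let $W$ be the column space of $U$. By Lemma \ref{lem:cov}(ii), there is a set $J$ with $|J|=o(n)$ and $\nu_J(W)\ge n^{-o(1)}$. Condition on all weights except those joining $J$ to $J^c$. For $a\notin J$, the $a$-th row of $\sqrt n(HU-UB)$ is a constant plus $\sum_{b\in J}\xi_{ab}(w_a-w_b)$. These rows are independent, and each has covariance at least $\nu_J(W)I$. By Lemma \ref{lem:tube}, with $\CZ$ a point, each has norm at most $\eps\log^2n$ with probability at most $n^{o(1)}\eps^d$. Summing over the set of exceptional rows, the pair has probability at most $\eps^{dn}n^{o(n)}$. Multiplying by \eqref{eq:net} gives $n^{-2\gamma n+o(n)}$.
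\end{proof}

\subsection{The random walk of the gaps}
From now on we use resampling (a). Let $i_1,\dots,i_k$ be indices, no two of them equal or adjacent. Let $W_j=\operatorname{span}(u_{i_j},u_{i_j+1})$ and $W=\bigoplus W_j$. Writing $Y=nH'_{W_j}$ in this basis of $W_j$, put
\[
\Bg_j=(Y_{22}-Y_{11},\,2Y_{12})\in\R^2,\qquad\Bg=(\Bg_1,\dots,\Bg_k).
\]
Then $\|\Bg_j\|$ is the gap between the two eigenvalues of $Y$.

\begin{lemma}\label{lem:fourier}
Let $n^{-2/5}\le\sigma\le1$ and $0<\gamma<1/100$. W.o.p., if the eigenvalues of $H_W$ lie in $[-\Lambda,\Lambda]$, then
\[
\big|\E(e^{\ii\langle f,\Bg\rangle}\mid H)\big|\le n^{-\omega(1)}\qquad\text{for all }n^\gamma/\sigma\le\|f\|\le n^{1/2+\gamma}.
\]
\end{lemma}
\begin{proof}
We have $\langle f,\Bg\rangle=n\tr(\Theta H'_W)$ for a block diagonal $\Theta$ with $\|\Theta\|_{HS}=\sqrt2\|f\|$. Put $\alpha_{ab}=\sqrt n\langle w_a-w_b,\Theta(w_a-w_b)\rangle$. By independence, our expectation has modulus at most
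\[
\exp\Big(-q\sum_{a<b}\big(1-|\E e^{\ii\alpha_{ab}\xi}|\big)\Big).
\]
If $\xi'$ is an independent copy of $\xi$, then $1-|\E e^{\ii x\xi}|\ge c\,\E\|x(\xi-\xi')/2\pi\|_{\R/\Z}^2$. Also $c\le|\xi-\xi'|\le C$ with probability at least $c$. So it suffices to show that $qS\ge n^c$, uniformly for $|h|$ in a compact subset of $(0,\infty)$, where
\[
S=\sum_{a,b}\|h\alpha_{ab}\|_{\R/\Z}^2 .
\]

{\bf Case 1:} $\|f\|\le n^{1/2-\gamma}$. By delocalization, $|h\alpha_{ab}|\le1/2$ for all $a,b$. Lemma \ref{lem:cov}(i) gives $qS\ge c\sigma^2\|f\|^2\ge cn^{2\gamma}$.

{\bf Case 2:} $\|f\|\ge n^{1/2-\gamma}$. We decouple by second differences, as is usual for quadratic forms \cite{CTV}. For vertices $a',b'$, let $y=2h\sqrt n\,\Theta(w_{a'}-w_{b'})\in W$. Then
\[
h(\alpha_{aa'}-\alpha_{ab'}-\alpha_{ba'}+\alpha_{bb'})=-(y(a)-y(b)).
\]
The average of $\|y\|^2$ over $(a',b')$ is $16h^2\|f\|^2$, and its maximum is at most $n^{o(1)}\|f\|^2$. So a fraction $n^{-o(1)}$ of the pairs $(a',b')$ satisfy $n^{-2\gamma}\le\|y\|/\sqrt n\le n^{2\gamma}$. For these pairs, Lemma \ref{lem:lattice} gives $\sum_{a,b}\|y(a)-y(b)\|_{\R/\Z}^2\ge n^{2-12\gamma}$. Summing over $(a',b')$ gives $16n^2S\ge n^{4-12\gamma-o(1)}$. Hence $qS\ge n^{1/5-13\gamma}$.
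\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
By chaining a bounded number of comparisons, we may assume that $t\le t'\le t^{0.9}$. Take
\[
\sigma=t^{0.8},\qquad r=t^{0.1}.
\]
In this proof, $C$ depends only on $k$. Let $(s,\Phi)$ stand for either $(t,\phi)$ or $(t',\phi')$, and put
\[
\Phi_s(\Bg)=s^{-2k}\prod_j\Phi_j(\|\Bg_j\|/s).
\]
We write $\Phi_s(x')$ for the same expression with $x'_{i_j}$ in place of $\|\Bg_j\|$. Also put $\theta(\la)=\prod_j\theta_j(\la_{i_j})$. Since $H'$ has the law of $H$, the quantity $A(s,\Phi)$ is $n^{-k}$ times the sum over tuples of $\E\,\theta(\la')\Phi_s(x')$. By Theorem \ref{thm:repulsion}, each term is at most $n^{C\gamma}$. So the $O(n^{k-1})$ tuples containing adjacent indices can be ignored. Fix any other tuple.

Let $\mathcal A$ be the event that, for all $j$,
\[
|\la_{i_j}|\le\Lambda+1,\qquad x_{i_j}\le n^\gamma\sigma,\qquad x_{i_j\pm1}>10r,
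\]
where nonexistent gaps count as infinite. It depends only on $H$, and Theorem \ref{thm:repulsion} gives $\P(\mathcal A)\le n^{C\gamma}\sigma^{2k}$.

\emph{Restriction to $\mathcal A$.} Suppose that $\theta(\la')\Phi_s(x')\ne0$. By $\|\Delta\|\le1$ and \eqref{eq:back}, the first two conditions hold w.o.p. If the third fails, Lemma \ref{lem:pert}(i) gives $x'_{i_j\pm1}\le11r$ for some $j$ and some sign. By Theorem \ref{thm:repulsion} for $k+1$ gaps of $H'$, the complement of $\mathcal A$ contributes at most $n^{C\gamma}r^2$ to the expectation.

\emph{Linearization.} On $\mathcal A$, apply Lemma \ref{lem:pert} with $\CE=\{\la_{i_j}\}$ and radius $r/n$. The corresponding subspace is exactly $W_j$. The function $\psi$ is at least $r$ times that of Lemma \ref{lem:resample}, so the hypothesis holds with $\beta=n^{o(1)}\sigma/r$. Hence
\[
\big|x'_{i_j}-\|\Bg_j\|\big|\le n^{o(1)}\sigma^2/r=n^{o(1)}t^{3/2},\qquad|\la'_{i_j}-\la_{i_j}|\le1/n .
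\]
Thus $\theta(\la')\Phi_s(x')$ and $\theta(\la)\Phi_s(\Bg)$ differ by at most $n^{o(1)}t^{1/2}s^{-2k}$. Both vanish unless $x'_{i_j}\le2n^\gamma s$ and $|\la'_{i_j}|\le\Lambda+2$ for all $j$. By Theorem \ref{thm:repulsion} again,
\begin{equation}\label{eq:lin}
\E\,\theta(\la')\Phi_s(x')=\E\big[1_{\mathcal A}\,\theta(\la)\,\E(\Phi_s(\Bg)\mid H)\big]+O(n^{C\gamma}t^{0.2}).
\end{equation}

\emph{Fourier inversion.} The Fourier transform of $\Phi_s$ is bounded by $1$ and equals $1+O(n^{C\gamma}s\|f\|)$. Since $s\ge n^{-1/2}$ and $\Phi$ is smooth, its integral in absolute value over $\|f\|\ge n^{1/2+\gamma}$ is $n^{-\omega(1)}$. By Lemma \ref{lem:fourier}, on $\mathcal A$ we have w.o.p.
\[
\E(\Phi_s(\Bg)\mid H)=(2\pi)^{-2k}\int_{\|f\|\le n^\gamma/\sigma}\E(e^{\ii\langle f,\Bg\rangle}\mid H)\,df+O\big(n^{C\gamma}s\,\sigma^{-2k-1}\big).
\]
The main term does not depend on $(s,\Phi)$. The error contributes at most $n^{C\gamma}s/\sigma\le n^{C\gamma}t^{0.1}$ to \eqref{eq:lin}. As $t\le n^{-\delta}$, all errors tend to zero when $\gamma$ is small enough.
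\end{proof}

\section{The Sum Rule: Proof of Theorem \ref{thm:sum}}

In this section $G=(H-z)^{-1}$ acts on $V$ and is extended by zero on $\1$. We write $\wb G=G(\bar z)$ and $m_n=n^{-1}\tr G$. Put $\eta=n^{-c_0/4}$. By Theorem \ref{thm:deloc}(iii), w.o.p.
\begin{equation}\label{eq:global}
m_n(E+\ii\eta)=m(E)+O(\eta)\qquad\text{for all }E .
\end{equation}
To compute divergences, we use the fact that the linear map $S\mapsto ASB^T+BSA^T$ on $\Sym(V)$ has trace $\tr A\tr B+\tr(AB)$.

\subsection{The adjacency part of an eigenvalue}
The following lemma adapts the standard variance argument for quantum ergodicity; see for instance \cite{AL}.

\begin{lemma}\label{lem:qe}
We have $\E\sum_i\big(\langle u_i,Xu_i\rangle-2\alpha(\la_i)\big)^2=O(\eta n\log n)$.
\end{lemma}
\begin{proof}
Take $z=E+\ii\eta$ with $|E|\le4\log n$. Let $B$ be the compression of $X-2\alpha(E)$ to $V$, and let $M=GB\wb G+\wb GBG$. In $\Div M$, differentiating the resolvents gives $-2n\Re m_n\tr(GB\wb G)+O(n\eta^{-3})$. Differentiating $B$ gives
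\[
-\sum_{a\ne b}\big(G_{aa}\wb G_{bb}+|G_{ab}|^2\big)=-|\tr G|^2+O(n\eta^{-2})=O(n^2).
\]
The error in \eqref{eq:div} is $O(n^{3/2}\eta^{-4})=O(n^2)$. Therefore
\[
\E\tr(XGB\wb G)=2\,\E\big[\Re m_n\tr(GB\wb G)\big]+O(n).
\]
Since $\tr(GB\wb G)=O(n/\eta)$, \eqref{eq:global} gives $\E\tr(BGB\wb G)=O(n)$. For $|E|>4\log n$ the same trace is w.o.p.\ $O(n/E^2)$. So
\[
\E\int_\R\tr(BGB\wb G)\,dE=O(n\log n).
\]

Expand the trace in the basis $u_i$. For $i\ne j$, the entry $B_{ij}$ does not depend on $E$, and
\[
\Re\int_\R\frac{dE}{(\la_i-z)(\la_j-\bar z)}=\frac{4\pi\eta}{(\la_i-\la_j)^2+4\eta^2}\ge0 .
\]
The $i$-th diagonal term is nonnegative, and its integral over $|E-\la_i|\le\eta$ is at least
$(2\eta)^{-1}(\langle u_i,Xu_i\rangle-2\alpha(\la_i))^2-C\eta$. The lemma follows.
\end{proof}

Now let $\theta$ be a weight supported in $[-\Lambda,\Lambda]$, and put
\[
t=n^{-\delta},\qquad s=t/n,\qquad z=E+\ii s .
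\]
Below, $c$ and the constant $C$ in $n^{C\delta}$ do not depend on $\delta$, and $\delta$ is small. By Theorem \ref{thm:deloc}, w.o.p.
\begin{equation}\label{eq:crude}
n^{-1}\sum_i|\la_i-z|^{-1}\le n^{\delta+o(1)}\ \text{ for all }E,\qquad\max_{a,b}|G_{ab}|\le n^{\delta+o(1)}\ \text{ for }|E|\le\Lambda .
\end{equation}

\begin{lemma}\label{lem:XG}
Define $\zeta(E)$ by $n^{-1}\tr(XG)=2\alpha(E)m_n-|m(E)|^2+\zeta(E)$. Then $\E\int\theta|\zeta|\,dE\le n^{-c}$.
\end{lemma}
\begin{proof}
We have
\[
\zeta(E)=\frac1n\sum_i\frac{\langle u_i,Xu_i\rangle-2\alpha(\la_i)}{\la_i-z}+\bigg(\frac2n\sum_i\frac{\alpha(\la_i)-\alpha(E)}{\la_i-z}+|m(E)|^2\bigg).
\]
The first sum is handled by Lemma \ref{lem:qe}, because $\int\theta|\la_i-z|^{-1}dE=O(\log n)$. In the second, replace $z$ by $z'=E+\ii\eta$. This costs $C\eta n^{-1}\sum_i|\la_i-z'|^{-1}\le n^{o(1)}\eta$. The summand is now a bounded $O(1/\eta)$-Lipschitz function of $\la_i$, so Theorem \ref{thm:deloc}(iii) lets us replace the average by an integral against $\rho$.

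The function $m^2$ belongs to the Hardy space $H^2$ and has imaginary part $2\pi\alpha\rho$ on the real line. Hence $\int2\alpha(x)\rho(x)(x-z')^{-1}dx=m(z')^2$. Our integral is therefore $m(z')^2-2\alpha(E)m(z')=-|m(E)|^2+O(\eta)$.
\end{proof}

\subsection{The loop equation}
With $m_n'=\partial_zm_n$, define
\[
Z=\int\theta(E)\Big[\frac43(\Im m_n)^3-\frac2n\Im m_n\Re m_n'+\frac2{n^3}\Im\tr(\wb G^2G)\Big]dE,\qquad Z_\infty=\frac{4\pi^3}3\int\theta\rho^3 .
\]

\begin{prop}\label{prop:loop}
W.o.p.\ $|Z|\le n^{C\delta}$. Moreover $\E(Z-Z_\infty)^2\le n^{-c+C\delta}$.
\end{prop}
\begin{proof}
The first claim follows from \eqref{eq:crude}. Put $h=m_n-\alpha(E)$, and consider the vector field
\[
M=\int\theta(E)\Im(\bar hG)\,dE .
\]
We have $\Div(\bar hG)=-\frac12\bar h(n^2m_n^2+nm_n')-n^{-1}\tr(\wb G^2G)$. Together with the definition of $\zeta$, this gives the exact identity
\begin{equation}\label{eq:loop}
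\Div M+\frac n2\tr(XM)=-\frac{n^2}2\int\theta\,\Im\Big[\bar hh^2+\pi^2\rho^2\bar h+\frac{\bar hm_n'}n+\frac{2\tr(\wb G^2G)}{n^3}-\bar h\zeta\Big]dE .
\end{equation}

\emph{Removing the holomorphic terms.} Let $f$ be $\theta$ times a fixed polynomial in $\alpha$ and $\rho$, and let $l\le3$. W.o.p.,
\begin{equation}\label{eq:holo}
\int f(E)\,m_n(E+\ii s)^l\,dE=\int f(E)\,m(E)^l\,dE+O(n^{-c+C\delta}).
\end{equation}
Indeed, the derivative of $\int f(E)m_n(E+\ii y)^ldE$ in $y$ is $-\ii\int f'm_n^l\,dE=O(n^{C\delta})$ for $y\ge s$. So we can raise the height from $s$ to $\eta$ and apply \eqref{eq:global}.

Now use the identities
\[
\Im(\bar hh^2)=\tfrac43(\Im m_n)^3+\tfrac13\Im h^3,\qquad\Im(\bar hm_n')=\Im(hm_n')-2\Im m_n\Re m_n' .
\]
By \eqref{eq:holo}, both $\int\theta\Im h^3$ and $\int\theta\pi^2\rho^2\Im\bar h$ equal $-\pi^3\int\theta\rho^3+O(n^{-c+C\delta})$. Integration by parts in $E$ gives $\int\theta hm_n'=O(n^{C\delta})$. With Lemma \ref{lem:XG}, we conclude that the right side of \eqref{eq:loop} is
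\begin{equation}\label{eq:loop2}
-\tfrac12n^2(Z-Z_\infty+\zeta'),\qquad\text{where }\E|\zeta'|\le n^{-c+C\delta}.
\end{equation}

\emph{Integration by parts.} Apply \eqref{eq:div} to the field $(Z-Z_\infty)M$. By the rank-one resolvent formula, the bound on $G_{ab}$ in \eqref{eq:crude} persists when one $X_e$ varies in its range. If $v=\Be_a-\Be_b$ and each $G_i$ is $G$ or $\wb G$, then
\[
|v^TG_1\cdots G_lv|\le s^{1-l}|v^TGv|\le n^{l-1+C\delta}.
\]
It follows that $Z$, $M_{ab}$ and their first two derivatives in $X_e$ are $O(n^{C\delta})$ throughout this range. So the error in \eqref{eq:div} is $O(n^{3/2+C\delta})$.

The divergence also contains the derivative of $Z$ in the direction $M$. We have $M=\sum_iy_iu_iu_i^T$ with $|y_i|\le\int\theta|h||\la_i-z|^{-1}dE\le n^{C\delta}$. The variable $Z$ depends only on the eigenvalues, and $|\partial Z/\partial\la_i|\le n^{C\delta}$ by \eqref{eq:crude} and formula \eqref{eq:ZP} below. So this derivative is $\sum_iy_i\,\partial Z/\partial\la_i=O(n^{1+C\delta})$. Thus
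\[
\E\Big[(Z-Z_\infty)\Big(\Div M+\frac n2\tr(XM)\Big)\Big]=O(n^{3/2+C\delta}),
\]
and \eqref{eq:loop2} completes the proof.
\end{proof}

\subsection{From the loop equation to small gaps}
\begin{proof}[Proof of Theorem \ref{thm:sum}]
Let $P_i=s/((\la_i-E)^2+s^2)$ and $P=\sum_iP_i$. Then $n\Im m_n=P$, $n\Re m_n'=P/s-2\sum P_i^2$, and $\Im\tr(\wb G^2G)=-\sum P_i^2/s$. Hence
\begin{equation}\label{eq:ZP}
Z=\frac1{n^3}\int\theta\bigg[\sum_i\Big(\frac{16}3P_i^3-\frac4sP_i^2\Big)+\sum_{i\ne j}\Big(8P_i^2P_j-\frac2sP_iP_j\Big)+8\sum_{i<j<l}P_iP_jP_l\bigg]dE .
\end{equation}
In the first two sums, replace $\theta(E)$ by $\theta(\la_i)$. By \eqref{eq:crude}, the error is w.o.p.\ at most
\[
Cn^{-3}\int s^{-1}P\sum_i|E-\la_i|P_i\,dE\le n^{-1+\delta+o(1)}.
\]
With $y=\la_i-\la_j$, direct integration gives
\[
\int P_iP_j\,dE=\frac{2\pi s}{y^2+4s^2},\qquad\int P_i^2P_j\,dE=\frac\pi2\,\frac{y^2+12s^2}{(y^2+4s^2)^2}.
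\]
Taking $y=0$ shows that the one-eigenvalue terms cancel. Writing $x_{ij}=n|\la_i-\la_j|$, we obtain w.o.p.
\begin{equation}\label{eq:Z23}
Z=Z_2+Z_3+o(1),\qquad Z_2=\frac1n\sum_{i\ne j}\theta(\la_i)\frac{32\pi t^2}{(x_{ij}^2+4t^2)^2},
\end{equation}
where $Z_3\ge0$ is the contribution of the triples in \eqref{eq:ZP}.

\emph{Triples.} Those with $|\la_j|>\Lambda+1$ contribute $o(1)$, because then $P_j\le s$ on the support of $\theta$. For the others, split the integral at $E=\la_j$ to get
\[
n^{-2}\int P_iP_jP_l\,dE\le\frac{Ct^2}{(x_{ij}^2+t^2)(x_{jl}^2+t^2)}.
\]
Put $b(x)=t/(\min(x,1)^2+t^2)$. By Theorem \ref{thm:deloc}(i), the sum of the right side over $i<j<l$, for fixed $j$, is at most $n^{o(1)}b(x_{j-1})b(x_j)$. By Theorem \ref{thm:repulsion} and a dyadic decomposition, this has expectation at most $n^{o(1)}t^2$ on $|\la_j|\le\Lambda+1$. So $\E Z_3\to0$.

\emph{Pairs.} Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Let $\phi$ be the $\gamma$-profile proportional to $\chi(x/n^\gamma)(x^2+4)^{-2}$, and put
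\[
Y=(nt^2)^{-1}\sum_i\theta(\la_i)\phi(x_i/t).
\]
We again use Theorems \ref{thm:deloc}(i) and \ref{thm:repulsion}. For fixed $i$, the terms of $Z_2$ with $j>i$ and $x_{ij}\ge n^\gamma t/2$ sum to at most
\[
n^{-1+o(1)}\,t^2\max\big(\min(x_i,1),\,n^\gamma t\big)^{-4},
\]
and similarly for $j<i$. So all these distant pairs contribute at most $n^{-2\gamma+o(1)}$ in expectation. A nonadjacent pair with $x_{ij}\le n^\gamma t$ forces two consecutive gaps below $n^\gamma t$. Such pairs contribute at most $n^{o(1)}t^{-2}(n^\gamma t)^4=o(1)$ in expectation, if $\gamma<\delta/3$. Each remaining pair is adjacent and is counted twice. Since $\int_{\R^2}(\|\Bg\|^2+4)^{-2}d\Bg=\pi/4$, we get $Z_2-16\pi^2Y\to0$ in probability. By Proposition \ref{prop:loop},
\begin{equation}\label{eq:Y}
Y-\frac\pi{12}\int\theta\rho^3\to0\quad\text{in probability}.
\end{equation}

\emph{Moments.} By \eqref{eq:Z23}, $0\le Y\le CZ_2\le C(Z+1)$ w.o.p. Proposition \ref{prop:loop} gives $\E|Z-Z_\infty|^{k+1}\le n^{-c+C(k+1)\delta}$, which is bounded for $\delta$ small in terms of $k$. So if $Y_j$ corresponds to the weight $\theta_j$, the product $Y_1\cdots Y_k$ is uniformly integrable, and \eqref{eq:Y} gives
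\[
\E\,Y_1\cdots Y_k=\prod_j\Big(\frac\pi{12}\int\theta_j\rho^3\Big)+o(1).
\]
The terms with a repeated index contribute $O(1/nt^2)=o(1)$. What remains is $A(t,(\phi,\dots,\phi))$.
\end{proof}

\section{The Law of the Minimum Gap: Proof of Theorems \ref{thm:poisson} and \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:poisson}]
We first remove the tails. Fix an integer $j\ge1$. By \eqref{eq:deg}, $\|X\|\le C$ and Weyl's inequality, there is $c_j>0$ such that, w.o.p., every $i$ with $\la_i^2>(\log n)/j$ is among the first or last $n^{1-c_j}$ indices. The unrestricted case of Theorem \ref{thm:repulsion} then gives
\[
\P\big(\exists\,i:\ \la_i^2>(\log n)/j,\ x_i\le jn^{-1/2}\big)\le n^{-c_j+o(1)}.
\]
Letting $j\to\infty$ slowly, we find a cutoff $\Lambda\to\infty$ such that, with probability $1-o(1)$, no point of our process with $|\la_i|>\Lambda$ lies in $B_1\cup\dots\cup B_l$.

Fix $k$ and take $t=n^{-1/2}$, so that $nt^2=1$ and $x_i/t=n^{3/2}(\la_{i+1}-\la_i)$. Let $\theta_j$ be weights, and let $\phi_j\ge0$ be fixed smooth compactly supported functions that are constant near $0$. Up to normalization, the $\phi_j$ are $\gamma$-profiles for every $\gamma>0$. Theorems \ref{thm:flat} and \ref{thm:sum} give
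\[
\E\sum_{i_1,\dots,i_k\text{ distinct}}\ \prod_j\theta_j(\la_{i_j})\phi_j(x_{i_j}/t)=\prod_j\Big(\frac\pi{12}\int\theta_j\rho^3\,dE\int_0^\infty2\pi y\,\phi_j(y)\,dy\Big)+o(1).
\]
Approximate the indicators of the sets $B_j\cap\{|E|\le\Lambda\}$ from above and below by such products. It follows that all joint factorial moments of the counts converge to those of independent Poisson variables with the stated means. This proves convergence in law. The set $\R\times[0,t]$ has mean $\kappa t^2$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $a_e$ be the edge indicators of $G(n,p)$, and take $\xi_e=(a_e-p)/\sqrt{p(1-p)}$. Since $\sum_e\ell_e$ acts on $V$ as multiplication by $n$, the eigenvalues of $L_n$ are $0$ and
\[
np+\sqrt{np(1-p)}\,\la_i,\qquad1\le i\le n-1 .
\]
W.o.p.\ the latter all exceed $np/2$, so the gap at $0$ is not the smallest. Therefore, w.o.p.,
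\[
n\,\delta_{\min}(L_n)=\sqrt{p(1-p)}\;n^{3/2}\min_i(\la_{i+1}-\la_i),
\]
and Theorem \ref{thm:poisson} applies.
\end{proof}

\end{document}
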